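\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\md}{{\mathfrak d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{assumptions}[lemma]{Assumptions}
\newtheorem{example}[lemma]{Example}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{claim}{Claim}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\labelenumi{\rm(\roman{enumi})}

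\begin{document}
\title[Entire curves in Calabi--Yau fibrations]
{Entire sections and dense entire curves in Calabi--Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a holomorphic counterpart, for Calabi--Yau fibres, of the theorem of
Graber, Harris and Starr. An algebraic family over the affine line whose
general fibre is a projective manifold with $c_1=0$ has a holomorphic section
as soon as it has local sections. These sections satisfy Runge approximation,
and their jets can be prescribed over any discrete set. The dimension, the
variation and the degenerations of the fibres are arbitrary.

As a consequence, a fibration with such fibres over a rationally connected or
abelian base contains dense entire curves, provided that it has no multiple
fibres in codimension one. One of these curves lifts to no ramified cover. For
fibrations over curves, multiple fibres being allowed, we obtain Campana's
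conjectural characterisation of special manifolds by entire curves. This covers
all smooth minimal models of Kodaira dimension one.

The proof is variational, and needs no rational or elliptic curves in the
fibres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper constructs holomorphic sections of families of Calabi--Yau
manifolds. By a {\em Calabi--Yau fibration} we mean a surjective projective
morphism between smooth complex algebraic varieties whose general fibre is
connected and has vanishing real first Chern class.

Let $\pi:Y\to\C$ be such a fibration over the affine line, and suppose that
each fibre has a reduced component. We show in Theorem~\ref{entire} that $\pi$
has a holomorphic section $f:\C\to Y$, and that one can ask at the same time
for the following:
\begin{itemize}
\item on a given closed disc, $f$ is as close as one wishes to a given section;
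\item $f$ has prescribed finite jets over a given discrete subset of $\C$;
\item $f(\C)$ is Zariski dense in $Y$.
\end{itemize}

The hypothesis on the fibres says exactly that local sections exist. So this is
a Hasse principle, with weak approximation, for Calabi--Yau manifolds over
$\C(z)$ and their points with values in the field of meromorphic functions.
Algebraic sections, which exist for rationally connected fibres by \cite{GHS},
need not exist here.

Campana \cite{Ca} conjectures that a projective manifold contains a dense
entire curve if and only if it is special. Campana and Winkelmann \cite{CW2}
found such curves in rationally connected manifolds, and in elliptic fibrations
over them without multiple fibres in codimension one. The latter result rests
on the sections of elliptic fibrations over $\C$ constructed by Buzzard and Lu
\cite{BL}. We replace the elliptic fibres by arbitrary projective manifolds
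with $c_1=0$ (Theorem~\ref{lift}). We also prove the conjecture, in both
directions, for Calabi--Yau fibrations over curves (Theorem~\ref{curves}).
The full conjecture is not proved here: singular and orbifold Calabi--Yau
fibres remain outside the scope of the argument.

The main step is to enlarge the domain of a section by an amount which does not
depend on the section, when the fibres are simply connected. We minimise a
weighted area among sections defined on indented discs, each indentation having
a price. A penalty keeps the section close to the given one on an inner disc.
This penalty could obstruct the variations that we need. A Sard type theorem
(\S\ref{sec-jets}) shows that it obstructs few of them, provided that a long
and generic jet is fixed at the origin. Ricci-flatness and holonomy then show
that filling in an indentation always costs less than its price, so that a
minimiser has no indentation (\S\ref{sec-var}).

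Two of the ideas come from other work. The second variation of the area along
a holomorphic frame which is unitary on the boundary is used by Du, Guo and Xie
\cite{DGX1} and by OpenAI \cite{O1}. Iwai \cite{Iw} gives an exposition, and
asks whether it can produce dense entire curves. The use of polynomial models
of discs, together with degree bounds and the coarea formula, follows Guo, Hou
and Xie \cite{GHX}, and is in the spirit of Yomdin \cite{Yo}.

\section{Special manifolds and the Runge property}

A projective manifold $X$ is {\em special} if $\kappa(X,L)<p$ for all $p>0$ and
all coherent subsheaves $L\subset\Omega^p_X$ of rank one. Rationally connected
manifolds and manifolds with $\kappa=0$ are special \cite{Ca}.

\begin{conjecture}[\cite{Ca}, {\cite[\S4]{CW2}}]\label{conj}
Each of the following properties holds if and only if $X$ is special.
\begin{enumerate}
\item The Kobayashi pseudodistance of $X$ is zero.
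\item $X$ contains a Zariski dense entire curve.
\item $X$ contains an entire curve which is dense in the metric topology.
\item Two general points of $X$ lie on an entire curve.
\item Every countable subset of $X$ lies on an entire curve.
\end{enumerate}
\end{conjecture}

Property (v) implies the four others. We shall deduce it from a stronger
property, which is better suited to fibrations. We write
$\D_\rho=\{|z|<\rho\}$ and $\D=\D_1$.

\begin{definition}
A complex manifold $X$ has the {\em Runge property} if every holomorphic map
from a neighbourhood of $\ov\D$ to $X$ is a uniform limit on $\ov\D$ of entire
curves, which can be taken to agree with it to any given order on any given
finite subset of $\ov\D$.
\end{definition}

This is the case of discs in $\C$ of the Oka-1 property of Alarc\'on and
Forstneri\v c \cite{AF}. It holds for Oka manifolds. Among these are complex
tori, rationally connected projective manifolds \cite[Theorem~1.10]{ADGWX}, and
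K3 surfaces (\cite{O2}; the first examples are in \cite{XZ}). Approximation
theorems for sections are known for families of tori, by Gromov's method of
sprays \cite{Gr}, and for families of rationally connected manifolds
\cite{DGX2}. Both use an abundant supply of entire curves in the fibres.

\section{Review of holomorphic discs}

Let $(Y,\omega)$ be a K\"ahler manifold. For a holomorphic map $g$ from a plane
domain to $Y$ we write $g^*\omega=|g'|^2\,dA$. Integrals over plane domains are
taken with respect to Lebesgue measure $dA$. The symbol $\oint$ denotes the
integral over $\partial\D$ with respect to arc length.

\subsection{Compactness}\label{compact}
For maps into a fixed compact subset of $Y$ there are $\eps_0,C>0$ such that
\begin{equation}\label{epsreg}
\int_{B(z,s)}|g'|^2\le\eps_0\quad\Longrightarrow\quad
|g'(z)|^2\le Cs^{-2}\int_{B(z,s)}|g'|^2 .
\end{equation}
A sequence of bounded area has a subsequence which converges locally uniformly,
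off a finite set, to a map holomorphic on the whole domain. An area of at least
$\eps_0$ concentrates at each point of this finite set. See
\cite[Chapter~4]{MS}.

\subsection{Frames and variations}\label{frames}
The holomorphic maps $g:\D\to Y$ of Sobolev class $W^{1,3}$ form a complex
Banach manifold. Its tangent vectors at $g$ are the holomorphic sections of
$g^*TY$ of class $W^{1,3}$. The pull-back by $g$ of a hermitian holomorphic
vector bundle has a holomorphic frame of class $W^{1,3}$ which is orthonormal
along $\partial\D$; this is the Wiener--Masani factorisation. See \cite{F1},
\cite[\S4]{O1} and \cite{Iw}.

If $g_t$ is a holomorphic family and $W=\partial_tg_t$, then $d\omega=0$ gives
\begin{equation}\label{variation}
\partial_t|g_t'|^2=\partial_z\langle W,g_t'\rangle,\qquad
\partial_t\partial_{\bar t}|g_t'|^2=\tfrac14\Delta|W|^2 .
\end{equation}

\subsection{Approximation}\label{approx}
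We use the following facts.

(a) A section of a holomorphic submersion, defined near a closed disc, has a
tubular neighbourhood. This is a neighbourhood which is fibrewise biholomorphic
to a neighbourhood of the zero section of a trivial bundle
\cite[Chapter~3]{F2}.

(b) Consider a union of disjoint closed discs and of disjoint smooth arcs
joining them. A continuous section over it, holomorphic near the discs, is a
uniform limit of sections holomorphic near the union (Mergelyan's theorem,
\cite[Chapter~3]{F2}).

(c) A holomorphic map from a disc in an affine curve to a quasi-projective
manifold is a locally uniform limit of Nash maps, with interpolation of
finitely many jets \cite[Theorem~1.1]{DLS}. Here a Nash map is one whose graph
lies in an algebraic curve.

(d) For sections, interpolation reduces to approximation. Blow up a point of
the given section, then the corresponding point of its strict transform, and so
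on, $k+1$ times. A section of the new family which is close to the strict
transform meets the last exceptional divisor. It therefore agrees with the
given section to order $k$.

We also need a form of Tougeron's implicit function theorem.

\begin{lemma}\label{tougeron}
Let $\pi:X\to B$ be a holomorphic map of complex manifolds. Let $g$ be a
holomorphic map from a neighbourhood of $\ov\D$ to $X$, such that $\pi$ is
submersive along $g(\partial\D)$. Given a finite set $\Sigma\subset\D$ and an
integer $k$, there are a finite set $\Sigma'\subset\D$ and an integer $k'$ with
the following property. Every holomorphic map $h$ which is close enough to
$\pi\circ g$ on $\ov\D$, and agrees with it to order $k'$ on $\Sigma'$, lifts
over $\D$ to a map close to $g$ which agrees with $g$ to order $k$ on $\Sigma$.
\end{lemma}

\begin{proof}
In tubular neighbourhoods of the two graphs, $\pi$ reads
$(z,x)\mapsto A(z)x+O(|x|^2)$. There are a holomorphic matrix $A'$ and a
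polynomial $\delta$ with zeros in $\D$ such that $AA'=\delta\cdot{\rm Id}$. We
may assume that $\delta$ vanishes to order $k+1$ on $\Sigma$. For
$x=\delta A'y$, the equation to be solved becomes $y+O(|y|^2)=h/\delta^2$. It
has a small solution when $h/\delta^2$ is holomorphic and small, and smallness
follows from the maximum principle.
\end{proof}

\section{Sections with a generic jet}\label{sec-jets}

The following setting is kept in this section and in the next one.

\begin{assumptions}\label{ass}
Let $F=(F_i)$ be a finite system of polynomials in
$(z,G)\in\C\times\C^{M+1}$, homogeneous in $G$ of a common degree at least $2$.
Let $R_0>1$, and let $Y$ be a connected component of the part of the scheme
$\{F=0\}\subset\C\times\P^M$ which lies over $\D_{R_0}$. We assume that $Y$ is
smooth of dimension $n+1$, where $1\le n<M$. We also assume that, for some
$0<r<1$, the projection $\pi:Y\to\D_{R_0}$ is a submersion over $r\le|z|<R_0$,
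with connected and simply connected fibres having trivial canonical bundle.
\end{assumptions}

Fix radii $r<r_1<\dots<r_9<1<R_1<R_0$. By Yau's theorem \cite{Ya} there is a
K\"ahler form $\omega$ near $\pi^{-1}(\ov\D_{R_1})$ which is Ricci-flat on the
fibres over $r_9\le|z|\le R_1$. (Cut off the fibrewise potentials by a function
of $z$, and add a large multiple of $i\,dz\wedge d\bar z$.)

Sections of $\pi$ lie in the locus where $\pi$ is submersive. We denote by
$T_\pi$ the vertical tangent bundle on this locus. Let $\Omega$ be a generator
of the line bundle $\pi_*K_{Y/\D_{R_0}}$. It is a relative volume form which
vanishes only on components of the finitely many singular fibres. Over
$r_9\le|z|\le R_1$ its norm is constant on each fibre.

We write $a\lesssim b$ for $a\le Cb$. {\em The constants $C$ do not depend on
the section $f_0$ below.} Inequalities are asserted only for $K$ large, and how
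large $K$ must be does depend on $f_0$.

\begin{proposition}\label{generic}
Let $f_0$ be a section of $\pi$ near $\ov\D_\rho$, where $r_9<\rho\le R_1$.
There are $\delta_0>0$ and sections $f_K$, converging to $f_0$ in
$C^1(\ov\D_\rho)$ as the integer $K$ tends to infinity, with the following
property. Let $f$ be a section over $\D_{r_9}$ such that
\begin{equation}\label{adm}
\int_{\D_{r_9}}|f'|^2\le K^2,\qquad
\sup_{\D_r}d(f,f_0)\le\delta_0,\qquad f\equiv f_K \bmod z^K .
\end{equation}
Then there is a polynomial $B$ of degree $\lesssim K$, divisible by $z^K$ and
with all its zeros in $\ov\D_{r_1}$, such that every holomorphic section $W$ of
$f^*T_\pi$ which is divisible by $B$ satisfies
\begin{equation}\label{small}
|W(z)|\le e^{-K}\,|z|\,(1+|f'(z)|)\,\|W\|\qquad(|z|\le r_1).
\end{equation}
Here $\|W\|$ is the $L^2$ norm on the annulus $r_3<|z|<r_6$.
\end{proposition}

What matters is that $\deg B$ is bounded by the {\em square root} of the bound
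on the area.

\subsection{A volume estimate}
For $G,v\in\C^{M+1}$ with $G\ne0$, let $|v|_G=|v\wedge G|/|G|^2$ be the
Fubini--Study length of $v$ at $[G]$. We put $|v|_0=0$.

\begin{lemma}\label{volume}
Let $Z\subset\C^N$ be an algebraic set, and let $d$ be the sum of the degrees
of its components. Let $\xi:\C^N\to\C^k$ be a coordinate projection, and let
$l_1,\dots,l_s:\C^N\to\C^{M+1}$ be linear maps. At a point $u$ put
\[
|v|_*^2=|v|^2+\frac1s\sum_j|l_j(v)|^2_{l_j(u)} .
\]
Assume that, at the general points $u$ of $Z$ with $|u|<2$, the map $\xi$ sends
the unit ball of $(T_uZ,|\cdot|_*)$ to a set whose volume is at most $\epsilon$
times that of the unit ball of $\C^k$. Then $\xi(Z\cap\{|u|\le1\})$ has measure
at most $C^Nd\epsilon$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We may assume that $Z$ is irreducible of dimension $e$ and dominates $\C^k$,
and we omit the $l_j$ which vanish on $Z$. Let
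$\beta=\frac i{2\pi}\partial\bar\partial|u|^2$ and
$\Theta=\beta+\frac1s\sum\frac i{2\pi}\partial\bar\partial\log|l_j|^2$. On
$Z\cap\{|u|<2\}$ the hypothesis gives
$\xi^*\beta^k\wedge\beta^{e-k}\le\epsilon\,\Theta^e$. On this ball $\beta$ is at
most $25$ times the Fubini--Study form of $\P^N$. So $\int\Theta^e\le26^ed$, by
Crofton's formula and B\'ezout's theorem. By Lelong's inequality, a general
fibre of $\xi|_Z$ which meets $\{|u|\le1\}$ has $\beta^{e-k}$-mass at least $1$
in $\{|u|<2\}$. Fubini's theorem concludes the proof.
\end{proof}

\subsection{Frames of moderate size}
Choose a linear form $\ell(z,G)$ in $G$, with polynomial coefficients, which
has no zero along $f_0$ over $\ov\D_\rho$. (Solve a B\'ezout identity for a lift
of $f_0$, and approximate its coefficients.) Let $G_*$ be the lift of $f_0(0)$
with $\ell(0,G_*)=1$. Choose linear forms $\ell_1,\dots,\ell_n$ such that
$x=(\ell_1,\dots,\ell_n)/\ell$ is a system of coordinates on the fibre at
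$f_0(0)$. Take $\delta_0$ so small that the sections satisfying \eqref{adm} stay,
over $\D_r$, in a compact part of a tubular neighbourhood of $f_0$ on which
$\ell\neq0$.

A section $f$ through $f_0(0)$ is determined modulo $z^K$ by the Taylor
coefficients $\xi=(\xi_1,\dots,\xi_{K-1})\in\C^{n(K-1)}$ of $x\circ f$. We shall
choose $f_K$ among the sections given in the tubular neighbourhood by
\begin{equation}\label{family}
\sum_{0<k<K}c_k(z/R_0)^k,\qquad c_k\in\C^n,\quad|c_k|\le K^{-3}.
\end{equation}
The map $(c_k)\mapsto\xi$ is triangular, and its $k$-th diagonal block is
$R_0^{-k}$ times a fixed invertible matrix. So the jets of these sections fill
a set of measure at least $e^{-CK^2}$. They satisfy $|\xi|\le e^{CK}$.

A section $f$ satisfying \eqref{adm} has a lift
$G:\D_{r_9}\to\C^{M+1}\setminus\{0\}$ with
\[
G(0)=G_*,\qquad |G|\le e^{CK^2}.
\]
Indeed, take a lift for which $-\log|G|$ is the Green potential of the
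Fubini--Study area. This potential is $\lesssim K^2$ at the origin, and we
rescale.

Let $N_1$ be a large constant multiple of $K^2$, to be fixed later. A {\em grid}
is a set $\Gamma=\{z^{N_1}=\varrho^{N_1}\}$, where $\varrho=r_4+jK^{-4}$ for
some integer $0\le j\le K^3$.

\begin{lemma}\label{moderate}
One can choose $f_K$ in the family \eqref{family} so that the following holds.
Let $f$ satisfy \eqref{adm}, let $\Gamma$ be a grid, and let $S$ be a set of at
most $K^{3/2}$ points in the annulus $r/2\le|z|\le r_1$. Then $f^*T_\pi$ has
holomorphic sections $V_1,\dots,V_n$ over $\D_{r_6}$ with
$V_i(0)=\partial/\partial x_i$ and
\[
|V_i|\le e^{CK}(1+|f'|)\ \text{ on }\Gamma\cup S,\qquad
|V_i|\le e^{CK^2}/|G|\ \text{ on }\D_{r_6}.
\]
The constant in the last inequality does not depend on the choice of $N_1$.
\end{lemma}

\begin{proof}
{\em Step 1: polynomial models.} Let $f$ satisfy \eqref{adm} for some member of
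the family \eqref{family}. Fix a minor of size $M-n$ of $\partial F/\partial G$
which is not zero at $(0,G_*)$, and let $\md(z)$ be its value at $(z,G(z))$. Let
$Q_0$ be the monic polynomial having the same zeros as $\md$ in $\ov\D_{r_7}$,
and let $Q=Q_0^2$. The inequalities of Jensen and Harnack give
$\deg Q\lesssim K^2$ and
\begin{equation}\label{minor}
e^{-CK^2}|Q_0|\le|\md|\le e^{CK^2}|G|\qquad\text{on }\D_{r_6}.
\end{equation}

Let $N_0$ be a large constant multiple of $K^2$, and put $N=2N_0+2\deg Q$. Let
$\tilde G$ be the polynomial of degree less than $N$ which is congruent to $G$
modulo $z^{2N_0}Q^2$. Hermite's formula for the remainder, applied on a circle
between $r_8$ and $r_9$, gives
\begin{equation}\label{hermite}
|G-\tilde G|\le\varkappa|Q_0|^4,\qquad|G'-\tilde G'|\le\varkappa|Q_0|^3
\qquad\text{on }\ov\D_{r_8}.
\end{equation}
Here and below, $\varkappa$ stands for $e^{-C'K^2}$, where $C'$ can be made as
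large as we wish by the choice of $N_0$. The powers of $Q_0$ make the
approximation accurate even at points where $|G|$ is extremely small.

For polynomials, let $\|\cdot\|_8$ be the $L^2$ norm on $|z|=r_8$. The pair
$(\tilde G,Q)$ has the following properties, for a constant $C_1$ independent of
$N_0$ and $N_1$:
\begin{itemize}
\item $Q$ is monic, $\deg Q\le C_1K^2$, $\deg\tilde G\le N$ and
$\tilde G(0)=G_*$;
\item $F(z,\tilde G)\equiv0\bmod z^{2N_0}Q^2$, and $x(\tilde G)$ has the jet
$\xi$;
\item $\|\tilde G\|_8$ and the coefficients of $1/\ell(\tilde G)\bmod z^K$ are
at most $e^{C_1K^2}$.
\end{itemize}
The last bound follows from Harnack's inequality on $\D_r$, where $\ell(G)$ has
no zero. Any pair with these properties will be called a {\em model} of $\xi$.

For a model $(\tilde G,Q)$, let $\cK$ be the space of the $E\in\C[z]^{M+1}$ of
degree at most $N$ such that $dF(\tilde G)E\equiv0\bmod z^{N_0}Q$, the
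differential being taken with respect to $G$. Given $\Gamma$ and $S$, let
$\cN(E)$ be the largest of the numbers
\begin{gather*}
e^{-4C_1K^2}\|E\|_8,\qquad |E(p)|_{\tilde G(p)}\quad(p\in\Gamma),\\
\inf_{t\in\C}\big(|t|+|E(p)+t\tilde G'(p)|_{\tilde G(p)}\big)\quad(p\in S).
\end{gather*}

\begin{claim}
There are $\Lambda\lesssim K$ and a jet $\xi$ of the family \eqref{family} with
the following property. For each model of $\xi$, each $\Gamma$ and $S$ on which
$\tilde G$ has no zero, and each unit vector $e\in\C^n$, there is $E\in\cK$ with
$dx(E(0))=e$ and $\cN(E)\le e^\Lambda$.
\end{claim}

{\em Step 2: the bad jets lie in the image of an algebraic set.} Suppose that
the property fails for $\xi$. By separation, there is a linear form $\theta$ on
$\C^n$, whose largest coordinate is $1$, such that
$|\theta(dx(E(0)))|\lesssim e^{-\Lambda}\cN(E)$ on $\cK$. By the Hahn--Banach
theorem we can write, for all $E$ of degree at most $N$,
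\begin{equation}\label{certificate}
\theta(dx(E(0)))=\alpha(E)+\sum_{p\in\Gamma\cup S}\beta_p(E(p))
+\lambda(dF(\tilde G)E).
\end{equation}
Here $\lambda$ is a linear form on tuples of polynomials of a fixed degree
$\lesssim K^2$, and it vanishes on the multiples of $z^{N_0}Q$. The forms
$\beta_p$ satisfy $\beta_p(\tilde G(p))=0$, and the quantities
\begin{equation}\label{dual}
e^{\Lambda+4C_1K^2}\alpha,\qquad
e^\Lambda\beta_p\otimes\tilde G(p)\ \ (p\in\Gamma\cup S),\qquad
e^\Lambda\beta_p(\tilde G'(p))\ \ (p\in S)
\end{equation}
have bounded norms.

Fix $\deg Q$, $\Gamma$, the cardinality of $S$ and the coordinate of $\theta$
which equals $1$. The number of such choices is polynomial in $K$. Forgetting
the inequalities, the data just described form an affine algebraic set $Z$. We
embed it by two groups of coordinates.

The first group consists of the quantities \eqref{dual}, of $\theta$, of $p$ and
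$1/p$ for $p\in S$, of $e^{-CK}\xi$, and of $e^{-C_1K^2}$ times $\tilde G$ and
$1/\ell(\tilde G)\bmod z^K$. We use an orthonormal basis for $\|\cdot\|_8$, and
multiply all these coordinates by $K^{-10}$.

The second group consists of $Q$, the quotients $F_i(\tilde G)/(z^{2N_0}Q^2)$,
$\lambda$, the $\beta_p$, the vectors $\tilde G(p)$ and $\tilde G'(p)$ for
$p\in S$, and the sums $\sum_{p\in S}p^k\beta_p$ for $k\le N$. We multiply these
by a number $\sigma>0$. Each bad $\xi$ comes from a point of $Z$ of norm at most
$1$, once $\sigma$ is small enough. Our bounds will not depend on $\sigma$, so
we can let $\sigma$ decrease to $0$ at the end.

There are $\lesssim K^2$ coordinates. The sums $\sum_Sp^k\beta_p$ are
polynomials of degree at most $N+1$ in $O(K^{3/2})$ variables, so their graph
has degree $e^{o(K^2)}$. The vectors $\tilde G(p),\tilde G'(p)$ with $p\in S$
are defined by $O(K^{3/2})$ equations of degree at most $N+1$. The remaining
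$O(K^2)$ equations have bounded degree. By B\'ezout's inequality, the degrees of
the components of $Z$ add up to at most $e^{CK^2}$.

{\em Step 3: proof of the claim.} We apply Lemma~\ref{volume}, the $l_j$ being
the vectors $\tilde G(p)$, $p\in\Gamma\cup S$. At a point of $Z$ of norm less
than $2$, all the bounds above hold up to a power of $K$. Consider a tangent
vector at a general such point. We denote its components by dots, and assume
that it has $|\cdot|_*$-norm at most $1$ and that
$\dot\xi_1=\dots=\dot\xi_{k-1}=0$, where $0<k<K$.

Let $c$ be the polynomial of degree less than $k$ congruent to
$\ell(\dot G)/\ell(\tilde G)$ modulo $z^k$. Then $\dot G-c\tilde G$ is killed
modulo $z^k$ by $dF$, $dx$ and $\ell$. These are jointly injective at $z=0$, so
$E=(\dot G-c\tilde G)/z^k$ is a polynomial, and $dx(E(0))=\dot\xi_k$.
Differentiating the congruence $F(\tilde G)\equiv0\bmod z^{2N_0}Q^2$ shows that
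$z^{2N_0}Q$ divides $dF(\tilde G)\dot G$. With Euler's identity this gives
$E\in\cK$. So the last term of \eqref{certificate} vanishes.

We have $\|E\|_8\le e^{4C_1K^2}$. Moreover
$\beta_p(E(p))=p^{-k}\beta_p(\dot G(p))$, and for $p\in S$ the vector
$\dot G(p)$ is the variation of $\tilde G(p)$ minus $\tilde G'(p)\dot p$. Hence
\eqref{certificate} and \eqref{dual} yield
\[
|\theta(\dot\xi_k)|\le e^{-\Lambda+CK}.
\]
The Jacobian of the projection to the rescaled jet is a product over $k$ of the
Jacobians of its $k$-th block on $\{\dot\xi_1=\dots=\dot\xi_{k-1}=0\}$. Each
block has norm at most $1$, and has a singular value at most $e^{-\Lambda+CK}$.
By Lemma~\ref{volume}, the bad jets have measure at most
$e^{CK^2-2\Lambda(K-1)}$. If $\Lambda$ is a large multiple of $K$, this is less
than the measure of the jets of \eqref{family}. The claim follows, and we take
for $f_K$ the section with the jet that it provides.

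{\em Step 4: return to $f$.} Apply the claim to the model of Step~1 and to the
$i$-th basis vector. We get $E$ with $\|E\|_8\le e^{5C_1K^2}$. The function
$dF(G)E$ is divisible by $z^{N_0}Q$, so the maximum principle gives
$|dF(G)E|\le\varkappa|Q_0|^2$ on $\D_{r_6}$. By Cramer's rule and
\eqref{minor}, we can add to $E$ a holomorphic term, of size at most
$\varkappa|G|$ and vanishing at $0$, so that the sum is killed by the $M-n$ rows
of $dF(G)$ which enter into $\md$. It is then killed by all the rows, since
$dF(G)$ has rank $M-n$. So it defines a section $V_i$ of $f^*T_\pi$. By
\eqref{minor} and \eqref{hermite}, $\tilde G$ has no zero on $\D_{r_6}$, and
replacing it by $G$ changes $|E|_{\tilde G}$ and $|\tilde G'|_{\tilde G}$ by at
most $\varkappa$. The bounds on $V_i$ thus follow from $\cN(E)\le e^\Lambda$.
\end{proof}

\subsection{Proof of Proposition~\ref{generic}}
Let $f$ satisfy \eqref{adm}. The points $z$ for which $f$ has area more than
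$\eps_0$ on $B(z,K^{-8})$ are covered by $O(K^2)$ discs of radius $2K^{-8}$. So
some grid $\Gamma$ contains none of them. By \eqref{epsreg} and the mean value
inequality, $|f'|\lesssim K^8$ and $|W|\lesssim K^8\|W\|$ on $\Gamma$. This holds
for all $W$ in the space $\mathcal H$ of holomorphic sections of $f^*T_\pi$ over
$\D_{r_6}$ with $\|W\|<\infty$.

We first show that, for each $S$ as in Lemma~\ref{moderate}, there is a subspace
of $\mathcal H$ of codimension at most $C_2K$ on which
\begin{equation}\label{onS}
|W(p)|\le e^{CK}(1+|f'(p)|)\,\|W\|\qquad(p\in S).
\end{equation}
Let $\|W\|=1$. Put $d_0=\Omega(V_1,\dots,V_n)$, and define $d_i$ by replacing
$V_i$ with $W$. Then $d_0W=\sum d_iV_i$. Since $\log|G|$ is subharmonic, the
circular means of $\log^+(1/|G|)$ are $\lesssim K^2$. The Poisson inequality, on
a circle between $r_5$ and $r_6$ on which $W$ has bounded $L^2$ norm, gives
$|d_i|\le e^{CK^2}$ on $\D_{r_5}$ for $0\le i\le n$. On $\Gamma$ we have
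$|d_i|\le e^{CK}$. The Lagrange interpolant of $d_i$ on $\Gamma$ is therefore at
most $e^{CK}$ on $\D_{r_3}$, and it differs from $d_i$ there by at most
$e^{CK^2}(\varrho/r_5)^{N_1}$. We fix $N_1$ so that this error is less than $1$.
Then $|d_i|\le e^{CK}$ on $\D_{r_3}$.

The order and the leading coefficient of $d_0$ at $0$ depend only on $f_0$. So
the monic polynomial $B_S$ formed with the zeros of $d_0$ in $\ov\D_{r_2}$ has
degree $\lesssim K$, and $|d_0/B_S|\ge e^{-CK}$ on $\ov\D_{r_1}$. If $B_S$
divides $W$, the maximum principle gives $|d_i/d_0|\le e^{CK}$ on $\ov\D_{r_1}$.
This proves \eqref{onS}.

We now pass from finite sets to the whole annulus $r/2\le|p|\le r_1$. For a
polynomial $B$, let $\nu(B)$ be the supremum of $|B(p)W(p)|/(1+|f'(p)|)$ over
$p$ in this annulus and $\|W\|\le1$. Start with $B_0=1$. Given $B_{j-1}$, choose
$p_j$ and $W_j$ which achieve at least half of $\nu(B_{j-1})$, and put
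\[
B_j=(z-p_j)B_{j-1},\qquad U_j=B_{j-1}W_j/\nu(B_{j-1}).
\]
Stop at $m=\lfloor C_2K\rfloor+1$, and let $S=\{p_1,\dots,p_m\}$. Let
$\lambda_i(U)$ be the component of $U(p_i)/(1+|f'(p_i)|)$ in the direction of
$U_i(p_i)$. The matrix $(\lambda_i(U_j))$ is triangular, its entries are at most
$1$ in modulus, and its diagonal entries are at least $1/2$. So its inverse has
norm at most $C^m$. Some combination $U=\sum c_jU_j$ with $\max|c_j|=1$
satisfies \eqref{onS}. Hence
\[
C^{-m}\le\max_i|\lambda_i(U)|\le e^{CK}\|U\|\le
e^{CK}C^m\big/\min_{j<m}\nu(B_j).
\]
Thus $\nu(B_j)\le e^{CK}$ for some $j<m$.

Take $B=z^{K'}B_j$. If $B$ divides $W$, then
$\|W/B\|\le C^mr_3^{-K'}\|W\|$. So on the annulus
$|W|\le e^{CK}(r_1/r_3)^{K'}(1+|f'|)\|W\|$. When $K'$ is a large multiple of $K$,
this gives \eqref{small} there, even with $e^{-2K}$ in place of $e^{-K}$. For
$|z|\le r/2$, apply the maximum principle to $W/z$ in the tubular neighbourhood
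of $f_0$. \qed

\section{Enlarging the domain of a section}\label{sec-var}

\begin{proposition}\label{enlarge}
Under Assumptions~\ref{ass}, there is $\eta>0$ with the following property. For
$1\le R\le R_1$, every section $f_0$ of $\pi$ defined near
$\ov\D_{Re^{-\eta}}$ is a uniform limit on $\ov\D_r$ of sections over $\D_R$.
\end{proposition}

The proof occupies the whole section. We begin with two lemmas.

\subsection{A function on the tangent bundle}
Let $Y_z$ be a fibre over $r_9\le|z|\le R_1$, and let $\mathsf R$ be its
curvature tensor. For a function $\Phi$ on $TY_z$ put
\[
\cD\Phi=\sum_j\partial\bar\partial\Phi(e_j^h,\bar e_j^h),
\]
where $(e_j)$ is a unitary basis and $e_j^h$ is the horizontal lift of $e_j$.
The next lemma is the only place where simple connectedness is used.

\begin{lemma}\label{phi}
There is a smooth real function $\Phi$ on $T_\pi$, over $r_9\le|z|\le R_1$, such
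that $\cD\Phi(v)>0$ for each $v\ne0$ for which the endomorphism
$\mathsf R(v,\bar v)$ is zero.
\end{lemma}

\begin{proof}
Let $\Phi_k(v)=|(\nabla^k\mathsf R)(v,\bar v)|^2$, the derivatives being taken
along the fibres. At a zero of $\Phi_k$, the value of $\cD\Phi_k$ is a positive
constant times that of $\Phi_{k+1}$. We look for $\Phi$ among the linear
combinations of the $\Phi_k$. By homogeneity, it is enough to consider the
compact set $\{|v|=1,\ \Phi_0(v)=0\}$.

If no combination works, the Hahn--Banach theorem gives a probability measure on
this set which annihilates all the $\cD\Phi_k$. By induction, all the $\Phi_k$
vanish on its support. Let $v$ be a point of the support. The metric of $Y_z$ is
real analytic, so the values of the $\nabla^k\mathsf R$ span the holonomy
algebra \cite[Chapters~II and III]{KN}. By the symmetry of the curvature tensor,
$\langle Av,v\rangle=0$ for all $A$ in this algebra. But the holonomy group is a
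product of groups $SU(k)$, $k\ge2$, and $Sp(k)$, with no flat factor \cite{Be}.
Each of them is transitive on its unit sphere. So some $A$ satisfies $Av=iv$, a
contradiction.
\end{proof}

\subsection{Indentations}
Let $L$ be a large integer. For $\zeta\in\partial\D$ put
\[
q_\zeta(z)=\frac1{L^2}\,\frac{\zeta+(1-1/L)z}{\zeta-(1-1/L)z},\qquad
P_\zeta(z)=\frac1{1+L^2|z-\zeta|^2}.
\]
On $\ov\D$ we have
\begin{equation}\label{herglotz}
|q_\zeta|\le2/L,\qquad
\Re q_\zeta\asymp L^{-1}\big(1+L(1-|z|)\big)P_\zeta .
\end{equation}
Let $\psi_{\zeta,t}$, $t\ge0$, be the flow of the Loewner equation
$\dot z=-zq_\zeta(z)$. It is holomorphic and injective near $\ov\D$, with
$|\psi_{\zeta,t}(z)|\le|z|$ and $\psi_{\zeta,t}'(0)=e^{-t/L^2}$. The image of
$\D$ contains $\D_{1-2t/L}$, and is indented near $\zeta$.

A {\em chain} is a finite sequence $(\zeta_1,t_1),\dots,(\zeta_m,t_m)$, possibly
empty. Its {\em length} is $m+\sum t_i$, and its {\em map} is
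$\psi=\psi_{\zeta_1,t_1}\circ\dots\circ\psi_{\zeta_m,t_m}$.

\begin{lemma}\label{indent}
The following statements hold for $L$ large.
\begin{enumerate}
\item There is an absolute constant $t_0$ such that $\psi_{\zeta,t_0}(\D)$ does
not meet $B(\zeta,10/L)$.
\item For each $N$ there is $c_N>0$ such that, for $t\le1$, the set
$\psi_{\zeta,t}(\D)$ omits the points with $|z-\zeta|\le N/L$ and
$1-|z|\le c_Nt/L$.
\item For $0<\eta<1/2$ there is a chain of length $\lesssim\eta L^2$ whose map
sends $\D$ into $\D_{e^{-\eta}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinate $y=L(1-\bar\zeta z)$, the equation tends to $\dot y=2/(1+y)$
as $L\to\infty$. For this limit equation, $(1+y)^2$ has derivative $4$. So the
backward trajectories starting from $|y|\le10$, $\Re y\ge0$ reach
$\Re y=-1/2$ in bounded time. This proves (i). Statement (ii) follows from
\eqref{herglotz}, again by running the flow backwards.

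For (iii), apply in turn the maps $\psi_{\zeta_j,1/4}$, where $\zeta_j=e^{ij/L}$
and $0\le j\le20L$, to a point $z$ with $|z|\ge1/2$. Each map changes the
argument by at most $1/(2L)$. So the angle between $\zeta_j$ and the moving point
increases by steps comparable to $1/L$, and by at least $10$ in all. Put
$s=1-|z|+1/L$. Either $\log|z|$ decreases by $1/L$ during the process, or
$\gtrsim Ls$ of the maps act at distance $\lesssim s$ from the point, and each of
these lowers $\log|z|$ by $\gtrsim1/(L^2s)$. In both cases $\log|z|$ decreases
by $\gtrsim1/L$. It remains to repeat the process $O(\eta L)$ times.
\end{proof}

\subsection{The functional}
We shall choose, in this order, a small constant $c$, a large constant $M_0$, a
small $\eps\le c$, and a small $\eta$. Then $R$ and $f_0$ are given, and $L$ is
taken large. The constants implicit in $\lesssim$ do not depend on
$M_0,\eps,\eta,R,f_0$ or $L$. We take $c=\eps_0/(t_0+4)$, and we put
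\[
K=\lceil C_0\sqrt\eta\,L\rceil ,
\]
with a constant $C_0$ specified below. Let $f_K$ be given by
Proposition~\ref{generic}, for $\rho=Re^{-\eta}$.

A {\em competitor} consists of a chain of length at most $K^2/c$, with map
$\psi$, and of a section $f$ of finite area over $\varphi(\D)$, where
$\varphi=R\psi$. We require that $f\equiv f_K\bmod z^K$, and we put
$g=f\circ\varphi:\D\to Y$. The map $\psi$ is injective, so
$\int|\psi'|^2\le\pi$, and $\psi'(0)\ge1-C\eta$. Hence
\begin{equation}\label{base}
\int_\D|\varphi'-R|^2\lesssim\eta .
\end{equation}
For $\eta$ small, it follows that $\varphi(\D)$ contains $\ov\D_{r_9}$, and that
$\varphi^{-1}$ maps this disc into a fixed compact subset of $\D$ with bounded
distortion.

The functional involves the following data.

\smallskip
$\bullet$ The weight $w(z)=1+k(L\log\frac1{|z|})+L^{-10}(1-|z|^2)$, where
$k(x)=x-x^2/2$ for $x\le1$ and $k(x)=1/2$ for $x\ge1$. It is superharmonic and
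decreases with $|z|$. We write $\cC=\{L\log\frac1{|z|}<1\}$ and
$\cC'=\{L\log\frac1{|z|}<\frac34\}$ for two collars of $\partial\D$ in $\D$.

$\bullet$ A function $\chi\ge0$ which is smooth off $0$, equals $-\log|z|$ near
$0$, and is positive exactly on $\D_{r_1}$. It defines the penalty
\[
\Pi(f)=K^4\Big(\int\chi|f'|^2-\int\chi|f_K'|^2\Big)_+^3 .
\]

$\bullet$ The function $\Phi$ of Lemma~\ref{phi}. We extend it smoothly to $TY$,
cut it off outside a large ball bundle, and normalise it by $|\Phi|\le1$. The
radius of the ball is taken larger than the bound for $|g'|/L$ given by
\eqref{epsreg} with $s=1/(4L)$.

$\bullet$ The uniform probability measure $\mu_\zeta$ on the disc of centre
$(1-\frac1{2L})\zeta$ and radius $\frac1{10L}$.

\smallskip
For a competitor we put
\begin{align*}
J=\int_\D w|g'|^2&+\Pi(f)+c\Big(m+\sum t_i\Big)\\
&+M_0\Big(\pi R^2-\int_\D|\varphi'|^2\Big)
-\eps\int\Phi(g'/L)\,d\mu_{\zeta_m}.
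\end{align*}
The last term is omitted if $m=0$. All the other terms are non-negative.

\begin{lemma}\label{exist}
The functional $J$ has a minimiser, and its minimum is at most $K^2/2$. As
$L\to\infty$, the minimising sections $f$ converge to $f_0$ uniformly on
$\ov\D_r$. In particular they satisfy \eqref{adm}.
\end{lemma}

\begin{proof}
The section $f_K$ and the chain of Lemma~\ref{indent}(iii) give $J\le K^2/2$,
if $C_0$ is large enough. Along a minimising sequence we may assume that $m$ is
constant and that the $(\zeta_i,t_i)$ converge. We then apply \S\ref{compact}.
No area concentrates at $0$, because $\int\chi|f'|^2$ is bounded, so the jet
passes to the limit. The first two terms of $J$ are lower semicontinuous by
Fatou's lemma, and the others converge.

A minimiser satisfies $\int\chi|f'|^2\le\int\chi|f_K'|^2+K^{-2/3}$. So as
$L\to\infty$ we can again apply \S\ref{compact}, on compact subsets of
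$\D_{r_1}$, and no area concentrates at $0$. Any limit has the same Taylor series
as $f_0$, and hence equals $f_0$. The same inequality then shows that no area
concentrates anywhere in $\D_{r_1}$.
\end{proof}

If the minimising chain is empty, $f$ is a section over $\D_R$. So it suffices
to show that, for suitable $\eps$ and $\eta$, the chain is empty for all large
$L$. {\em From now on we consider a minimiser with $m\ge1$}, and we write
$\zeta=\zeta_m$, $q=q_\zeta$, $P=P_\zeta$ and $\mu=\mu_\zeta$. We may assume
$2\eps<c$. Then $t_m>0$, since otherwise removing the last term of the chain
would lower $J$.

Replacing $g$ by $g\circ\psi_{\zeta',t}$ does not change $\Pi$. Since $w$ is
decreasing and $w\ge1$, it lowers the first term of $J$ by at least the area of
$g$ on $\D\setminus\psi_{\zeta',t}(\D)$. For $t\le t_0+1$ it raises the fourth
term by $O(M_0\eta)$, by \eqref{base}. Appending $(\zeta',t_0)$ to the chain, we
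obtain for $\eta$ small
\begin{equation}\label{box}
\int_{\D\cap B(\zeta',10/L)}|g'|^2\le\eps_0\qquad
\text{for all }\zeta'\in\partial\D .
\end{equation}
So $|g'|\lesssim1/(1-|z|)$ when $1-|z|\le2/L$. Increasing $t_m$ by $t\le1$
instead, we obtain
\begin{equation}\label{layer}
\int_{\D\setminus\psi_{\zeta,t}(\D)}|g'|^2\le ct+2\eps+CM_0\eta .
\end{equation}

The last two terms of $J$ depend smoothly on this parameter $t$. So, for our
fixed minimiser, the left side of \eqref{layer} is in fact $O(t)$. As
$\Re q>0$ on $\ov\D$, the area of $g$ on $\{1-|z|<s\}$ is $O(s)$. By
\eqref{epsreg}, $|g'|=O((1-|z|)^{-1/2})$, and therefore $g\in W^{1,3}$. In a
frame of $g^*TY$ as in \S\ref{frames}, the coefficients of $g'$ belong to the
Hardy space $H^2$.

\subsection{The second variation}
Let $(s_j)$ be a holomorphic frame of $g^*T_\pi$ which is orthonormal on
$\partial\D$. Let $\mathsf B$ be the Blaschke product having the same zeros as
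$B\circ\varphi$, where $B$ is given by Proposition~\ref{generic}. Put
\[
e_j=\mathsf Bs_j,\qquad h=(\langle e_i,e_j\rangle),\qquad H=\tr h .
\]
If the $a_j$ are holomorphic near $\ov\D$, then $W=\sum a_je_j$ is tangent to a
holomorphic family of competitors with the same chain. By \eqref{variation},
integration by parts and \eqref{small}, the first derivative and the Laplacian
of $\Pi$ along this family are bounded respectively by
\begin{equation}\label{penalty}
e^{-K/2}\|W\|_{L^2(\D)}\qquad\text{and}\qquad e^{-K}\|W\|^2_{L^2(\D)} .
\end{equation}

Let $\cL(W)=\partial_t\partial_{\bar t}\Phi(g_t'/L)$. Near the support of $\mu$
we have $|g'|\lesssim L$. So Cauchy's estimates give, on this support,
\begin{equation}\label{barrier}
|\partial_t\Phi(g_t'/L)|^2+|\cL(W)|\lesssim
L^2\int_{\cC'\cap B(\zeta,1/L)}|W|^2 .
\end{equation}

\begin{lemma}\label{second}
On $\cC$ we have $|\log\det h|\lesssim\sqrt\eta$. For each function $a$ which is
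holomorphic near $\ov\D$, with $|a|\le1$ on $\D$,
\begin{multline}\label{levi}
L^2\int_\cC\frac{|a|^2(H-n)}{|z|^2}+L^{-10}\int_\D|a|^2H
+4\eps\sum_j\int\cL(ae_j)\,d\mu\\
\lesssim\int_\D|a'|^2+K\oint|a|^2+\eta .
\end{multline}
\end{lemma}

\begin{proof}
Write $|\Omega|^2=e^{-\gamma(z)}$ over $r_9\le|z|\le R_1$, and extend $\gamma$
smoothly to the disc. The holomorphic function $\Omega(e_1,\dots,e_n)$ has
$\lesssim K$ zeros, all in a fixed compact subset of $\D$. Its squared modulus
on $\partial\D$ is $e^{-\gamma\circ\varphi}$. So on $\cC$
\[
\log\det h=\log|\mathsf B_1|^2+\gamma\circ\varphi
-\mathcal P[\gamma\circ\varphi],
\]
where $\mathsf B_1$ is the Blaschke product with these zeros and $\mathcal P$ is
the Poisson integral. The first term and its derivative are $O(K/L)$ and $O(K)$
on $\cC$. The rest is the Green potential of a density which is
$O(|\varphi'|^2)$. It is therefore bounded by a multiple of
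$\mathcal P[|\varphi|^2]-|\varphi|^2$, and by \eqref{base} this is
$\lesssim\eta+1-|z|$. We obtain the first assertion, and also
\begin{equation}\label{flux}
\oint|a|^2\,\partial_r\log\det h\lesssim
K\oint|a|^2+\int_\D|\varphi'|^2\,\mathcal P[|a|^2]
\lesssim K\oint|a|^2+\eta .
\end{equation}

The Laplacian of $J$ along $ae_j$ is non-negative. Summing over $j$, and using
\eqref{variation} and \eqref{penalty}, we get
\[
4\eps\sum_j\int\cL(ae_j)\,d\mu\le\int_\D w\,\Delta u+4e^{-K}\int_\D u,
\qquad u=|a|^2H .
\]
Green's formula reads
\[
\int_\D w\,\Delta u=\oint\big(\partial_ru+(L+2L^{-10})u\big)
-L^2\int_\cC\frac u{|z|^2}-4L^{-10}\int_\D u .
\]
In the boundary terms we may replace $H$ by $n+\log\det h$. Indeed, the
difference is $O(|h-{\rm Id}|^2)$. Its circular means are $o(1-|z|)$, because
$h-{\rm Id}$ is of class $W^{1,2}$ and vanishes on $\partial\D$. Now subtract
Green's formula for $n|a|^2$ and the weight $1+k(L\log\frac1{|z|})$, whose left
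side is at most $6n\int|a'|^2$. With \eqref{flux}, this gives \eqref{levi}.
\end{proof}

\begin{lemma}\label{bounded}
We have $\int_\D H\lesssim L^{11}$, and
$L^2\int_{\cC\cap B(\zeta',3/L)}H\lesssim1$ for all $\zeta'\in\partial\D$. The
matrices $h$ and $h^{-1}$ are bounded on $\cC'$.
\end{lemma}

\begin{proof}
For $\eps$ small, \eqref{barrier} allows us to absorb the third term of
\eqref{levi} into $L^2\int_\cC|a|^2H$. The first two bounds follow by taking
$a=1$ and $a=1/(1+L(1-\bar\zeta'z))$.

On $U=\cC\cap B(\zeta',3/L)$ we have $\Delta\log H\ge-C|g'|^2$. The Green
potential in $\D$ of the density $|g'|^2{\bf1}_U$ is bounded, by \eqref{box} and
the inequality $|g'|\lesssim1/(1-|z|)$. So $H$ is comparable on $U$ to a
subharmonic function. This function has bounded mean on $U$, and is bounded along
$\partial\D$. Hence $H\lesssim1$ on $\cC'\cap B(\zeta',2/L)$. As $\det h$ is
close to $1$, the inverse of $h$ is bounded too.
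\end{proof}

\subsection{The first variation}
Put
\[
A=\int_\cC P\,|g'|^2 .
\]
This is essentially the area of $g$ near the last indentation. We are going to
bound it from below. By \eqref{variation} and Stokes' formula, the
$(1,0)$-derivative of $\int w|g'|^2$ in the direction $W$ is
\begin{equation}\label{first}
\frac12\oint\langle W,zg'\rangle-\int_\D w_z\langle W,g'\rangle .
\end{equation}

\begin{lemma}\label{speed}
$\displaystyle\frac1L\oint P|g'|^2\lesssim A+\eps^2+\frac1L\oint P|\varphi'|^2$.
\end{lemma}

\begin{proof}
Let $\partial^h$ be the lift of $\partial/\partial z$ to $Y$ which is orthogonal
to the fibres. On $\cC'$ write $zg'=\sum b_je_j+z\varphi'\partial^h$. As $zg'$
and the $e_j$ are holomorphic, Lemma~\ref{bounded} gives
\[
|b|\lesssim|g'|,\qquad|\bar\partial b|\lesssim|\varphi'|\,|g'| .
\]
We estimate $\oint P|b|^2$ by duality. Let $u=\sum u_kz^k$ be a $\C^n$-valued
trigonometric polynomial with $\oint|u|^2/P\le1$. Let $\sigma(x)$ be equal to
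$0$, $x$, $1$ for $x\le0$, $0\le x\le1$, $x\ge1$ respectively. Put
\[
u_+=\sum\sigma(k/L)\,u_kz^k,\qquad
u_-=\sum(1-\sigma(k/L))\,\bar u_kz^{-k}.
\]
Then $u=u_++\ov{u_-}$ on $\partial\D$. With $y=L(1-\bar\zeta z)$ we have
$|1+y|^2\asymp1/P$ on $\ov\D$. The commutator of the Fourier multiplier
$\sigma(k/L)$ with multiplication by $y$ has norm at most $1$. So the polynomials
$(1+y)u_+$ and $(1+y)z^Lu_-$ have bounded norms in $H^2$.

By Lemma~\ref{bounded} and \eqref{box}, the restrictions to $\cC$ of $LH\,dA$
and of $|g'|\,dA$ are Carleson measures with bounded constants. We shall use
Carleson's embedding theorem for both.

The first derivative of $J$ in the direction $W=\sum u_{+,j}e_j$ vanishes. We
apply \eqref{first}, \eqref{penalty} and \eqref{barrier}. Outside $\cC$ we have
$|w_z|\le L^{-10}$ and $|u_+|\lesssim\sqrt L$. So, by Lemma~\ref{bounded}, this
region and the penalty contribute $O(L^{-3})$. What remains is
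\[
\Big|\oint u_+\cdot\bar b\Big|\lesssim
L\int_\cC|u_+|\sqrt H\,|g'|+\eps\sqrt L\lesssim\sqrt L\,(\sqrt A+\eps).
\]
For $u_-$ we use Stokes' formula, with a radial cut-off supported in $\cC'$:
\[
\Big|\oint u_-\cdot b\Big|\lesssim
\int_{\cC'}|u_-|\,(L+|\varphi'|)\,|g'|\lesssim
\sqrt{LA}+\Big(\oint P|\varphi'|^2\Big)^{1/2}.
\]
In the last step, $|u_-\varphi'|$ is written as the product of $|(1+y)u_-|$ and
$|\varphi'/(1+y)|$. The two estimates bound $\oint P|b|^2$, and the lemma
follows.
\end{proof}

\begin{lemma}\label{lower}
If $M_0$ is a large enough constant and $\eps$ is small, then $A\gtrsim1$.
\end{lemma}

\begin{proof}
We vary $t_m$ in both directions. Put $W_0=-zqg'$. Let $W$ be a holomorphic
section of $g^*TY$ of class $W^{1,3}$ such that $W-W_0$ is vertical and divisible
by $z^K$. The map which sends a disc $g$ to $\pi\circ g$ and to the jet of the
associated section is a submersion of Banach manifolds. So such sections $W$
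exist, and each is the velocity of a curve of competitors along which $t_m$
varies at unit speed. The derivative of $J$ along this curve is zero.

The coefficients of $W-W_0$ in the frame $(s_j)$ lie in $z^KH^2$. Approximating
them by polynomials, we can make $W$ tend to $W_0$ in $H^2$. By \eqref{first},
the expression for the derivative of $J$ passes to the limit. In the direction
$W_0$, the section $f$ does not vary, so $\Pi$ contributes nothing. We also have
$|W_0|\lesssim1$ near the support of $\mu$. We obtain
\[
c+M_0\oint\Re q\,|\varphi'|^2=
\oint\Re q\,|g'|^2+\int_\D\Re q\,|2zw_z|\,|g'|^2+O(\eps).
\]
By \eqref{herglotz} and Lemma~\ref{speed}, the right side is at most
$C(A+\eps+\oint\Re q\,|\varphi'|^2)$. We take $M_0=C$.
\end{proof}

\subsection{Proof of Proposition~\ref{enlarge}}
We now choose $\eta$ in terms of $\eps$. On the half-plane $\Re y>0$, the
functions $1/(1+y/y_0)$, $y_0>0$, all have the same Dirichlet integral, and their
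derivatives tend weakly to $0$ in $L^2$ as $y_0\to\infty$. A suitable finite
average $a$ of them therefore satisfies
\[
|a|\le1,\qquad\int|a'|^2\le\eps^2,\qquad|a-1|\le\eps\ \text{ for }|y|\le2,
\qquad a=O(1/|y|).
\]
We substitute $y=L(1-\bar\zeta z)$. Then $L\oint|a|^2$ and $L^2\int_\cC|a|^2$ are
bounded in terms of $\eps$. Recall that $K\lesssim\sqrt\eta\,L$, and that
$H\ge n(\det h)^{1/n}\ge n-C\sqrt\eta$ on $\cC$. So we can choose
$\eta\le\eps^2$ so small that \eqref{levi} implies
\begin{equation}\label{final}
L^2\int_\cC|a|^2(H-n)_++4\eps\sum_j\int\cL(ae_j)\,d\mu\lesssim\eps^2 .
\end{equation}

Suppose that the proposition fails for all these values of $\eta$. Then, for a
sequence $\eps\to0$, there are $R$, $f_0$ and arbitrarily large $L$ for which a
minimiser has $m\ge1$. Express $g$ in the coordinate $y$. By \eqref{box}, a
subsequence converges on the strip $0<\Re y<2$ to a holomorphic map $g_\infty$.
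By \eqref{base}, this map has values in a single fibre $Y_z$, with
$r_9\le|z|\le R_1$.

The map $g_\infty$ is not constant. Indeed, $A\gtrsim1$ by Lemma~\ref{lower}.
The region $|y|\ge N$ contributes $O(1/N)$ to $A$, by \eqref{box}. In the region
$|y|\le N$, the points with $1-|z|\le c_Nt/L$ contribute at most $ct+o(1)$, by
\eqref{layer} and Lemma~\ref{indent}(ii). So a definite area remains in a compact
subset of the strip.

By Lemma~\ref{bounded}, we may assume that the $e_j$ converge on
$0<\Re y<3/4$ to a holomorphic frame of $g_\infty^*TY_z$. The Gram matrix of this
frame has determinant $1$. The second term of \eqref{final} is $O(\eps)$ by
\eqref{barrier}, so the trace of this matrix is at most $n$ where $|y|<2$. The
limit frame is therefore unitary there. A frame which is holomorphic and unitary
is parallel. Hence $\mathsf R(g_\infty',\ov{g_\infty'})=0$ on this region, which
contains the support of $\mu$.

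Finally, divide \eqref{final} by $\eps$ and drop its first term. Since the limit
frame is parallel, $\sum_j\cL(ae_j)$ converges to $\cD\Phi(g_\infty')$. We get
\[
\int\cD\Phi(g_\infty')\,d\mu\le0 .
\]
By Lemma~\ref{phi}, the integrand is positive except at the isolated zeros of
$g_\infty'$. This contradiction proves the proposition. \qed

\section{Sections of Calabi--Yau fibrations}

By a disc in a Riemann surface we mean the image of $\D$ under a holomorphic
embedding of a neighbourhood of $\ov\D$.

\begin{theorem}\label{runge}
Let $\pi:Y\to S$ be a Calabi--Yau fibration over an affine curve. Let
$U\Subset U'$ be discs in $S$, such that each fibre over $\ov{U'}$ has a reduced
component. Let $\Sigma\subset U'$ be finite, and let $f$ be a holomorphic section
defined near $\ov U\cup\Sigma$. Then $f$ is a uniform limit on $\ov U$ of
holomorphic sections defined near $\ov{U'}$, which agree with $f$ to any given
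order on $\Sigma$.
\end{theorem}

\begin{proof}
By \S\ref{approx}(d), it is enough to approximate $f$ on $\ov U\cup\Sigma$.
Enlarge $U'$ slightly. Add to $\Sigma$ the critical values of $\pi$ in
$\ov{U'}\setminus\ov U$, and choose local sections at the new points. Join the
points of $\Sigma\setminus\ov U$ to $\ov U$ by disjoint arcs, and apply
\S\ref{approx}(b). We can then replace $U$ by a disc which is a thin
neighbourhood of this configuration. So we may assume that $\pi$ is smooth over
$\ov{U'}\setminus U$, and we need only approximate on $\ov U$. These reductions
do not change the general fibre. We distinguish three cases.

\smallskip
{\em Case 1: the general fibre is simply connected.} Its canonical bundle is then
trivial, and we may assume that it is not a point. Choose a regular function on
$S$ which embeds a neighbourhood of $\ov{U'}$ in $\C$. Together with a projective
embedding of a smooth compactification of $Y$, it realises the part of $Y$ over
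this neighbourhood inside an algebraic subvariety of $\C\times\P^M$.

Choose a continuous family of polynomials $p_s$, $0\le s\le1$, injective near
$\ov\D$, such that $p_s(\ov\D)\subset p_{s'}(\D)$ for $s<s'$. We ask that
$p_0(\D)$ and $p_1(\D)$ be small neighbourhoods of $\ov U$ and $\ov{U'}$. Such a
family is obtained by truncating the Riemann maps of a smooth, strictly
increasing family of domains.

Let $I$ be the set of the $s$ for which $f$ is a limit on $\ov U$ of sections
defined near $p_s(\ov\D)$. It is an interval containing $0$. Let $s_*=\sup I$.
The pull-back of the family by $p_{s_*}$ satisfies Assumptions~\ref{ass}, with an
$r$ such that $\ov U\subset p_{s_*}(\D_r)$. Let $\eta$ be given by
Proposition~\ref{enlarge}, and take $1<R\le R_1$ with $Re^{-\eta}<1$. For
$s\in I$ close to $s_*$, the set $p_s(\D)$ contains
$p_{s_*}(\ov\D_{Re^{-\eta}})$. So $f$ is a limit on $\ov U$ of sections over
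$p_{s_*}(\D_R)$. It follows that $I=[0,1]$.

\smallskip
{\em Case 2: the general fibre is an abelian variety.} We use Gromov's Oka
principle (\cite{Gr}, \cite{FP}) in the following form. Consider a surjective
submersion over a Stein manifold, and a holomorphically convex compact subset of
the base. Suppose that fibre-dominating sprays exist locally over the complement
of this subset. Then a continuous section which is holomorphic near the subset is
approximated on it by global holomorphic sections.

We apply this to the submersive locus of $\pi$, over a disc slightly larger than
$U'$. The section $f$ extends continuously across the annulus. Over the annulus,
the fibrewise exponential map is a dominating spray.

\smallskip
{\em Case 3: the general case.} Let $Y^0\to S^0$ be the smooth part of the
family, and let $F$ be one of its fibres. The group $\pi_1(F)$ is virtually
abelian \cite{Be}. Choose in it a characteristic free abelian subgroup $\Lambda$
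of finite index. The sequence
\[
1\to\pi_1(F)\to\pi_1(Y^0)\to\pi_1(S^0)\to1
\]
is exact, and $f$ splits it over $\pi_1(U\cap S^0)$. The latter group is a free
factor of the free group $\pi_1(S^0)$, so the splitting extends to $\pi_1(S^0)$.
The subgroup $\Lambda\rtimes\pi_1(S^0)$ defines a finite \'etale cover of $Y^0$
with connected fibres, to which $f$ lifts. Complete this cover to a Calabi--Yau
fibration over $S$ which maps to $Y$. The lift of $f$ extends over $\ov U$, by
finiteness and properness. We may thus assume that $\pi_1(F)$ is free abelian.

The Albanese map of a compact K\"ahler manifold with $c_1=0$ is a holomorphic
fibre bundle, by a theorem of Calabi (see \cite{Be}). In our case it induces an
isomorphism of fundamental groups. So its fibres are simply connected, and they
have $c_1=0$. Consider the map from $Y^0$ to its relative Albanese torsor. After
modifications over $S\setminus S^0$, it extends to a morphism
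$\alpha:Y\to\mathcal A$, where $\mathcal A\to S$ is a fibration as in Case~2.

By Case~2 and \S\ref{approx}(c), we can approximate $\alpha\circ f$ near $\ov U$
by a Nash section $u$ defined near $\ov{U'}$, with interpolation of any finite
set of jets. (A Nash map close to a section becomes a section after a Nash change
of variable.) By Lemma~\ref{tougeron}, $u$ lifts near $\ov U$ to a section $f_1$
of $Y$ which is close to $f$. The disc $u(\ov{U'})$ lifts to an affine open part
$S'$ of the normalisation of its Zariski closure. A resolution of the main
component of $Y\times_{\mathcal A}S'$ is a fibration as in Case~1. It has the
section $f_1$ over $\ov U$, and smooth fibres over $\ov{U'}\setminus U$. Applying
Case~1 to it, and projecting to $Y$, we obtain the theorem.
\end{proof}

\begin{theorem}\label{entire}
Let $\pi:Y\to\C$ be a Calabi--Yau fibration, each fibre of which has a reduced
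component. Let $\Sigma\subset\C$ be closed and discrete, and let $f$ be a
holomorphic section defined near the union of $\Sigma$ and of a closed disc. Then
$f$ is a uniform limit on the disc of holomorphic sections $\C\to Y$ with Zariski
dense image, which agree with $f$ to prescribed finite orders at the points of
$\Sigma$. In particular, $\pi$ has a holomorphic section.
\end{theorem}

\begin{proof}
Enlarging $\Sigma$, we may assume that $f(\Sigma)$ is Zariski dense. Apply
Theorem~\ref{runge} along an exhaustion of $\C$ by discs, with summable errors.
\end{proof}

\begin{example}
Let $F\in\C[z][G_0,\dots,G_{d-1}]$ be a form of degree $d\ge3$ which defines a
smooth hypersurface over $\C(z)$. This is the first case beyond the range of
Tsen's theorem. Suppose that $F=0$ has a non-zero solution in convergent power
series at each point of $\C$. Then it has a solution in entire functions without
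common zeros, whose graph is Zariski dense.
\end{example}

\section{Dense entire curves in Calabi--Yau fibrations}

\subsection{Lifting the Runge property}
We say that $\pi:X\to B$ has {\em no multiple fibres in codimension one} if the
pull-back of each prime divisor of $B$ has a reduced component which dominates
that divisor. Equivalently, the set $B_{\rm bad}$ of the points over which $\pi$
is nowhere submersive has codimension at least two.

\begin{theorem}\label{lift}
Let $\pi:X\to B$ be a Calabi--Yau fibration between projective manifolds, with no
multiple fibres in codimension one. If $B$ has the Runge property, then so has
$X$.
\end{theorem}

\begin{proof}
It is enough to approximate a disc $g$, with interpolation, by maps defined near
$\ov\D_R$ for any given $R$, since this can be iterated. We perturb $g$ in a
tubular neighbourhood, keeping the prescribed jets, and enlarge its domain
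slightly. We may then assume that $\pi\circ g(\partial\D)$ misses the
discriminant of $\pi$, and that approximation and interpolation are required only
inside $\D_\rho$, for some $\rho<1$. Let $\Sigma'$ and $k'$ be given by
Lemma~\ref{tougeron}. We may assume that $\Sigma'\subset\D_\rho$.

Approximate $\pi\circ g$ on $\ov\D$ by an entire curve $h$ with the same
$k'$-jets on $\Sigma'$. In a tubular neighbourhood of its graph over
$\ov\D_{2R}$, add a small general constant vector multiplied by a polynomial which
vanishes to high order on $\Sigma'$ and nowhere else. The new map avoids
$B_{\rm bad}$ on $\rho\le|z|\le R$. By \S\ref{approx}(c) we can make it a Nash
map, still denoted by $h$, with the same properties. By Lemma~\ref{tougeron}, it
has a lift $g_1$ over $\D$ which is close to $g$.

The graph of $h$ over $\D_R$ is a disc in a smooth affine curve $S$ which maps to
$B$. A resolution of the main component of $X\times_BS$ is a Calabi--Yau
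fibration over $S$. It has the section $g_1$ over $\D$. It also has local
sections at all points of $\rho\le|z|\le R$, because $h$ avoids $B_{\rm bad}$
there. Theorem~\ref{runge} now gives the required maps.
\end{proof}

\begin{proposition}\label{universal}
Let $X$ be a projective manifold with the Runge property, and let
$\mathsf M\subset X$ be countable. There is an entire curve $g$ whose image
contains $\mathsf M$, and such that every holomorphic map from a neighbourhood of
$\ov\D$ to $X$ is a uniform limit on $\ov\D$ of translates $g(z+a)$.
\end{proposition}

\begin{proof}
Choose a sequence of discs $\gamma_j$ which is dense for the uniform topology,
which contains the constant maps with values in $\mathsf M$, and in which each
term occurs infinitely often. Suppose that an entire curve $g_j$ and a radius
$R_j$ are given. Place $\gamma_{j+1}$ on a unit disc disjoint from
$\ov\D_{R_j}$, and join the two discs by a segment. By \S\ref{approx}(b),(d),
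both maps are approximated by a single map on a simply connected neighbourhood of
this configuration, with the same values at the centres of all the discs placed
so far.

Transport this map to $\D$ by the Riemann map, approximate it by an entire curve,
and compose the result with a polynomial approximation of the Riemann map. Both
approximations can keep the values at the centres. This gives $g_{j+1}$. We
choose $R_{j+1}\ge R_j+1$ so that $\D_{R_{j+1}}$ contains the configuration. If
the errors are summable, the limit of the $g_j$ has the required properties.
\end{proof}

\begin{corollary}\label{tower}
Let $X=X_k\to\dots\to X_0$ be a sequence of Calabi--Yau fibrations between
projective manifolds, none of which has multiple fibres in codimension one.
Suppose that $X_0$ is rationally connected or is an abelian variety. Then $X$ has
the Runge property, and satisfies properties {\rm(i)--(v)} of
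Conjecture~\ref{conj}.
\end{corollary}

\begin{example}
A general hypersurface of bidegree $(d,n+2)$ in $\P^k\times\P^{n+1}$, where
$d,k,n\ge1$, contains a dense entire curve. For $d>k+1$ it has Kodaira dimension
$k$.
\end{example}

\subsection{Fibrations over curves}
Let $\pi:X\to C$ be a Calabi--Yau fibration from a projective manifold onto a
curve. For $b\in C$, let $m_b$ be the least multiplicity of a component of the
fibre over $b$. Put $\Delta_\pi=\sum_b(1-1/m_b)\,b$.

\begin{theorem}\label{curves}
Conjecture~\ref{conj} holds for $X$. More precisely, specialness of $X$ and each
of the properties {\rm(i)--(v)} are equivalent to $\deg(K_C+\Delta_\pi)\le0$.
\end{theorem}

\begin{proof}
The general fibres of $\pi$ are special, so the core map of $X$ contracts them.
Hence $X$ is special if and only if $(C,\Delta_\pi)$ is not of general type
\cite{Ca}.

Suppose that $\deg(K_C+\Delta_\pi)>0$. The Kobayashi pseudodistance of the
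orbifold $(C,\Delta_\pi)$ is then a distance, and $\pi$ does not increase
distances \cite{CW1}. So (i) fails. All entire curves lie in fibres, so (ii)--(v)
fail as well.

Suppose that $\deg(K_C+\Delta_\pi)\le0$. There is a finite map $C'\to C$, with
$C'$ rational or elliptic, all of whose ramification indices over $b$ are
divisible by $m_b$. If $C=\P^1$ and $\Delta_\pi$ has at most two points, we take
a cyclic cover. Otherwise $(C,\Delta_\pi)$ is a quotient of $\P^1$ or of an
elliptic curve. Let $X'$ be a resolution of the main component of $X\times_CC'$.
The fibration $X'\to C'$ has local sections everywhere, so it has no multiple
fibres. By Corollary~\ref{tower}, $X'$ satisfies (v). Since $X'$ surjects onto
$X$, so does $X$.
\end{proof}

\begin{corollary}
Conjecture~\ref{conj} holds for projective manifolds of any dimension with $K_X$
nef and $\kappa(X)\le1$.
\end{corollary}

\begin{proof}
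By the abundance theorem (\cite{O3}, see also \cite{HJL}), $K_X$ is semiample. It
defines a Calabi--Yau fibration onto a point or a curve. Apply
Corollary~\ref{tower} or Theorem~\ref{curves}.
\end{proof}

\begin{remark}
To reach all special manifolds along these lines, one would need
Theorem~\ref{runge} for fibres which are singular minimal models or orbifold
pairs. The argument of \S\ref{sec-var} uses a smooth Ricci-flat metric along the
boundary of the disc, and does not cover this case.
\end{remark}

\section{Entire curves which lift to no ramified cover}

Corvaja and Zannier \cite{CZ} asked for entire curves which do not lift to a
given ramified cover. In \cite[\S9]{CW2}, the property $NHP^+$ asks for a single
curve which works for all such covers at once. It is obtained there for Galois
covers of rationally connected manifolds and of tori. The obstruction by trees
introduced in that paper gives the following result, with no Galois condition.

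\begin{theorem}
Let $X$ be a projective manifold with the Runge property, for instance one of
those in Corollary~\ref{tower}. Then $X$ contains a dense entire curve which
lifts to no finite cover $\tau:X'\to X$, with $X'$ normal and irreducible, that
is ramified over a non-empty divisor.
\end{theorem}

\begin{proof}
We show that the curve $g$ of Proposition~\ref{universal} has this property. Let
$\tau$ be such a cover, and fix a point $x$ outside its branch divisor $E$. From
each $x'\in\tau^{-1}(x)$, choose a path in $X'\setminus\tau^{-1}(E)$ which ends
close to a general point of the ramification divisor. Project this path to $X$,
and attach to its end a small holomorphic disc transversal to $E$. Following the
path, the boundary of the small disc, and the path backwards gives a loop whose
monodromy moves $x'$.

By \S\ref{approx}(b), this tree of paths and discs is approximated by a single
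holomorphic disc $\gamma$. So for each sheet over $\gamma(0)$ there is a loop in
$\D\setminus\gamma^{-1}(E)$, based at $0$, whose monodromy moves that sheet. The
same is true for every disc close to $\gamma$, and no such disc lifts to $X'$.
Some translate of $g$ is close to $\gamma$, so $g$ does not lift.
\end{proof}

\end{document}
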